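\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}_2}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\X{{\mathcal X}}
\def\I{{\mathcal I}}
\def\K{{\mathcal K}}
\def\t{\theta}
\def\ct{{\rm ct}}
\def\Mod{\operatorname{Mod}}
\def\Mp{\operatorname{Mp}}
\def\Sp{\operatorname{Sp}}
\def\SL{\operatorname{SL}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Small weights and the Schottky-Jung roots]{Modular forms of small weight on Teichm\"uller space and the Schottky-Jung square roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the modular forms of weight less than 2 on all finite \'etale covers of the moduli space of curves of compact type, in every genus. Each of them is the restriction of a unique Siegel modular form. This gives analogues for curves of the Serre-Stark theorem and of Freitag's description of singular forms by theta series. The bound is sharp for every $g\ge3$: it fails in weight 2 for the square roots of products of eight theta constants that occur in the Schottky-Jung relations. We also show that a form of weight at most 2 is determined by its values on products of elliptic curves, and that the Torelli group acts on such forms through characters of order at most two.
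\end{abstract}
\maketitle

\section{Introduction}
\subsection*{Square roots of theta constants}

A chiral amplitude of string theory is a section of a power of the Hodge line bundle $\lambda$ on a cover of the moduli space of curves $\M_g$. Such sections are called Teichm\"uller modular forms. In practice one looks for them among Siegel modular forms, or algebraic expressions in theta constants, and it is a basic question how much is lost by doing so.

Something is certainly lost. Tsuyumine \cite{Ts} showed that every even theta constant has a holomorphic square root on Teichm\"uller space; see also \cite{SB}. The ansatz of Grushevsky \cite{Gr} for the superstring measure uses such roots in genus 5, where its modularity was proved by Salvati Manni \cite{SM}. Grushevsky and Salvati Manni \cite{GSM} computed its cosmological constant from the Schottky-Jung relations, which are linear relations among the weight 2 forms
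\begin{equation}\label{root}
 R_{N+m}:=\prod_{n\in N+m}\sqrt{\t_n}.
\end{equation}
Here $N+m$ is an even coset of a three-dimensional isotropic subspace $N\subset\F^{2g}$. Unlike the individual $\sqrt{\t_n}$, the products (\ref{root}) are unbranched when a curve degenerates to two curves joined at a point. They thus live on finite \'etale covers of the moduli stack $\M_g^\ct$ of curves of compact type. These covers correspond to the finite index subgroups of the mapping class group that contain all separating Dehn twists, and they include all the usual level covers.

\subsection*{Singular modular forms}

Siegel modular forms of small weight are well understood at every level. In genus one and weight $1/2$ they are theta series, by the theorem of Serre and Stark \cite{SS}. In genus $g$ and weight less than $g/2$ they are singular, and are described by theta series in the work of Resnikoff, Howe and Freitag \cite{Re,Ho,Fr2}. The proofs rest on Hecke operators, on Fourier expansions, or on the real symplectic group. None of these is available on Teichm\"uller space.

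For curves, much is known about the line bundles on level covers \cite{Pu}, and less about their sections. In genus 3 the relation with Siegel forms at level one is known, see \cite{CFG}. Codogni and Shepherd-Barron \cite{CSB}, extending the non-vanishing theorem of \cite{GSM}, proved that no non-zero stable Siegel form vanishes on the Jacobians of all genera. This is a statement about the injectivity of restriction. Carpi and Codogni \cite{CC} construct Teichm\"uller modular forms of level one from vertex operator algebras and compare them with Siegel forms. We are concerned here with surjectivity, at all levels simultaneously.

\subsection*{Summary of results}

Our main result, theorem \ref{main}, is the following.

\smallskip
{\it For every $g\ge3$, every modular form of weight $1/2$, $1$ or $3/2$ on a finite \'etale cover of $\M_g^\ct$ is the restriction of a unique Siegel modular form.}
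\smallskip

In particular every such form of weight $1/2$ is a combination of unary theta series (corollary \ref{theta}). In proposition \ref{sharp} we show that the statement fails in weight 2, for every $g\ge3$, because of the roots (\ref{root}). Thus the Schottky-Jung relations sit in exactly the first weight in which these covers carry more modular forms than the moduli spaces of abelian varieties do.

The proof has three steps. First we show that a form of weight at most 2 which vanishes on all products of elliptic curves is zero (theorem \ref{identity}). For this we use curves with $g$ elliptic tails, as in Eisenbud and Harris \cite{EH}, and the classical division by Igusa's form $\chi_{10}$ in genus 2. Next we use the Johnson homomorphism to show that a non-trivial character of the Torelli group forces more vanishing than a weight below 2 allows (theorem \ref{torelli}). Finally we extend the form to Siegel space. In genus 4 this uses the Schottky form, and in higher genus we construct the Fourier series of the extension.

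Our method does not reach weight 8, the weight of the superstring ansatz, and we make no claim about that case.

\section{Notations}

Fix a closed oriented surface $S$ of genus $g$ and a symplectic basis $a_i,b_i$ of $H:=H_1(S,\Z)$. Let $\Mod_g$ be the mapping class group, $\I_g$ the Torelli group, and $\K_g\subset\I_g$ the subgroup generated by separating twists. For $g\ge3$ the Johnson homomorphism is an isomorphism
$$
 \I_g/\K_g\simeq\Lambda^3H/H.
$$
We use two of its standard properties, see \cite{J1,J2}. The elements of $\I_g$ supported on a subsurface $S'$ of genus 3 with one boundary component map onto the image of $\Lambda^3H_1(S')$. Dragging a one-holed torus with symplectic basis $a,b$ around a loop of class $x$ in its complement gives the element $\pm a\wedge b\wedge x$.

The orbifold fundamental group of $\M_g^\ct$ is $\Mod_g/\K_g$, cf.~\cite{Bo}. Let $\X_g$ and $\X_{g,1}$ be the universal covers of $\M_g^\ct$ and $\M_{g,1}^\ct$. They are manifolds, since automorphisms of a stable curve of compact type act faithfully on homology. The period map $\tau:\X_g\to\H_g$ to Siegel space is holomorphic, and it is an isomorphism for $g=2$. We write $\psi$ for the cotangent line at a marked point, and $A'$ for the transpose of $A$.

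Let $G_g$ and $\Mp_g$ be the double covers of $\Mod_g/\K_g$ and $\Sp(g,\Z)$ obtained by choosing a holomorphic square root of $\det(C\tau+D)$. For $k\in\frac12\Z$, $k>0$, they act on functions by
$$
 F|\gamma:=\det(C\tau+D)^{-k}\,F\circ\gamma .
$$
Let $T_k(g)$ be the space of holomorphic functions on $\X_g$ fixed by some subgroup of finite index in $G_g$. Let $A_k(g)$ be the corresponding space of Siegel modular forms on $\H_g$, with the usual condition at the cusps if $g=1$. We put $T_k(1):=A_k(1)$. For $g\ge2$ subgroups of finite index in $\Sp(g,\Z)$ are congruence subgroups. We are interested in the restriction map
$$
 \tau^*:A_k(g)\longrightarrow T_k(g).
$$

No growth condition is needed for $g\ge3$. Indeed, holomorphic sections of powers of $\lambda$ on $\M_g$ extend to $\overline{\M}_g$, cf.~\cite{Ic}. Applying this to the elementary symmetric functions of the translates of $F^2$, we see that $F^2$ is locally bounded near the boundary, as a section of $\lambda^{2k}$. For the same reason, a form on Teichm\"uller space for a finite index subgroup containing $\K_g$ extends to an element of $T_k(g)$.

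We use two results on Siegel modular forms.

\begin{thm}[\cite{Fr1}]\label{vanishing}
A holomorphic modular form for $\Sp(2,\Z)$ of weight $\operatorname{Sym}^m\otimes\det^k$ with $k<0$ is zero.
\end{thm}

\begin{thm}[\cite{Re,Fr2}]\label{singular}
If $\sum a(T)e^{2\pi i\tr(T\tau)}\in A_k(g)$ and $2k<g$, then $a(T)=0$ for all $T$ of rank greater than $2k$.
\end{thm}

Write $S$ as the union of a sphere with $g$ holes and $g$ one-holed tori, the $i$-th one carrying $a_i,b_i$. For $g\ge3$, pinching the $g$ boundary curves gives an immersion
$$
 Y:=\H_1^g\times\overline{\M}_{0,g}\longrightarrow\X_g,
$$
along which $\tau=\diag(\tau_{11},\dots,\tau_{gg})$. For $g\le2$ let $Y$ be the set of diagonal matrices. We call the translates of $Y$ {\it flags}. A form $F$ is constant along $\overline{\M}_{0,g}$, so its restriction to $Y$ is a function $F^0$ on $\H_1^g$.

More generally, let $I\subset\{1,\dots,g\}$ have $r$ elements, $2\le r<g$. Choose a curve in the holed sphere cutting off a subsurface $S_I$ that contains exactly the tori indexed by $I$. Pinching this curve and the boundaries of the other tori, and fixing the rational component if there is one, we get a map $\X_{r,1}\times\H_1^{g-r}\to\X_g$. By the Birman exact sequence, the fiber of $\X_{r,1}\to\X_r$ over a smooth curve is a connected covering of that curve. On this fiber $F$ descends to a finite covering, and so is constant. Thus $F$ defines a function
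$$
 F_I\ \hbox{ on }\ \X_r\times\H_1^{g-r},
$$
whose restriction to the standard flag is $F^0$. It has a Fourier expansion in the last $g-r$ variables, with non-negative exponents and coefficients in $T_k(r)$.

\section{Restriction to products of elliptic curves}

Let $B\subset\M_{2,1}^\ct$ be the codimension two locus of curves with two elliptic tails, attached to a rational component that carries the marked point. All our estimates come from the following lemma.

\begin{lm}\label{pair}
Let $\sigma\ne0$ be a section of $\lambda^k\otimes\psi^m$, $m\ge0$, on a connected finite \'etale cover of $\M_{2,1}^\ct$. If $\sigma$ vanishes to order at least $m+j$ along the whole preimage of $B$, then $5j\le2k$.
\end{lm}

\begin{proof}
We may assume $j>0$. Taking norms and powers multiplies $k,m,j$ by a common factor. So we may also assume that the cover is trivial, $k$ is an integer, $m$ is even and $4$ divides $j$.

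Pull $\sigma$ back to the universal curve over $\H_2$, where $\psi$ is the relative dualizing sheaf. Since $-1\in\Sp(2,\Z)$ acts trivially on $\lambda$, on each smooth fiber $\sigma$ is an $m$-differential invariant under the hyperelliptic involution. As $m$ is even, this means that
$$
 \sigma=\sum_{i=0}^m f_i(\tau)\,\omega_1^i\omega_2^{m-i},
$$
where $\omega_1,\omega_2$ are the normalized differentials. The vector $f=(f_i)$ is a modular form of weight $\operatorname{Sym}^m\otimes\det^k$, which a priori may have poles along the reducible locus.

Near the node of a fiber over $\tau_{12}=0$, the universal curve has coordinates $u_1,u_2,\tau_{11},\tau_{22}$, with $\tau_{12}=u_1u_2$ and $B=\{u_1=u_2=0\}$. On a reducible fiber, $\omega_1$ is zero on the component $u_1=0$ and is a nowhere vanishing holomorphic differential on the other one. Hence $\omega_1$ is $u_1$ times a local generator of $\psi$. Likewise $\omega_2$ is $u_2$ times a local generator. If $f_i$ has order $e_i$ along $\tau_{12}=0$, the initial form of the $i$-th summand along $B$ is therefore a non-zero multiple of
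$$
 u_1^{i+e_i}u_2^{m-i+e_i}.
$$
These monomials are distinct for distinct $i$. So $\sigma$ has order $m+2\min e_i$ along $B$, and all $e_i\ge j/2$.

The divisor of Igusa's form $\chi_{10}$ is twice the reducible locus. Thus $f/\chi_{10}^{j/4}$ is holomorphic, of weight $\operatorname{Sym}^m\otimes\det^{k-5j/2}$, and theorem \ref{vanishing} applies.
\end{proof}

\begin{thm}\label{identity}
Let $k\le2$ and $g\ge1$. If $F\in T_k(g)$ vanishes on all flags, then $F=0$.
\end{thm}

\begin{proof}
For $g=1$ there is nothing to prove, and for $g=2$ we apply lemma \ref{pair} with $m=0$ and $j=2$. Let $g\ge3$, suppose $F\ne0$, and let $\mu\ge1$ be the smallest order of vanishing of $F$ along a flag. Recall that the conormal bundle of a boundary stratum is a sum of line bundles, one for each node, namely the product of the two cotangent lines there. The initial form of $F$ along a stratum splits accordingly into the coefficients of monomials in the smoothing parameters.

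Suppose first that $g=3$, and let $\nu$ be the order of $F$ along any boundary divisor. For a fixed general elliptic tail, the leading coefficient is a non-zero section of $\lambda^k\otimes\psi^\nu$ on a finite cover of $\M_{2,1}^\ct$. It vanishes to order at least $\mu-\nu$ over $B$. Since $k<5/2$, lemma \ref{pair} gives $\mu-\nu\le\nu$. But a flag is the transverse intersection of three branches of the boundary. So $F$ vanishes to order at least $3\mu/2$ along every flag, which is a contradiction.

Now let $g\ge4$. Consider the stratum of curves consisting of a smooth rational component, $g-2$ elliptic tails, and one tail in $\M_{2,1}^\ct$. Let $Z$ be any lift of it to $\X_g$, and let $\nu$ be the order of $F$ along $Z$. We claim that
\begin{equation}\label{numu}
 \nu\ge\mu.
\end{equation}
Denote by $s$ the smoothing parameter of the genus 2 tail, and by $t_3,\dots,t_g$ the others. Take a monomial $s^mt_3^{n_3}\cdots t_g^{n_g}$ of degree $\nu$ that occurs in $F$. When the other components are fixed and general, its coefficient $\sigma$ is a non-zero section of $\lambda^k\otimes\psi^m$ on a finite cover of $\M_{2,1}^\ct$. At a point over $B$ there are two more nodes, with parameters $u_1,u_2$, and
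$$
 u_1=u_2=t_3=\dots=t_g=0
$$
defines a flag. So $\sigma$ vanishes there to order at least $\mu-\sum n_i=m+(\mu-\nu)$. Lemma \ref{pair} now gives (\ref{numu}).

Choose a flag along which $F$ has order exactly $\mu$, and fix general elliptic tails. Some coefficient of the initial form is a non-zero section $P$ of $\bigotimes\psi_i^{n_i}$ on $\overline{\M}_{0,g}$, with $\sum n_i=\mu$. Number the tails so that $n_1>0$.

Let $D_{1j}\subset\overline{\M}_{0,g}$ be the divisor where the points $1$ and $j$ come together. A general point of $D_{12}$ lies on one of the strata $Z$. If $P$ has order $m$ along $D_{12}$, then in the coordinates above $u_1^{n_1}u_2^{n_2}s^mt_3^{n_3}\cdots t_g^{n_g}$ occurs in $F$. By (\ref{numu}) we get $m\ge n_1+n_2$. In the same way $P$ has order at least $n_1+n_j$ along each $D_{1j}$.

Restrict $P$ to a general fiber of the map forgetting the first point. On this curve $\psi_1$ has degree $g-3$ and every other $\psi_j$ has degree one, and the curve meets each $D_{1j}$. Hence
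$$
 (g-3)n_1+\sum_{j>1}n_j\ \ge\ \sum_{j>1}(n_1+n_j)=(g-1)n_1+\sum_{j>1}n_j,
$$
contradicting $n_1>0$.
\end{proof}

\section{The action of the Torelli group}

The group $\I_g/\K_g$ is abelian and acts on $T_k(g)$ with finite orbits. So $T_k(g)$ is a direct sum of eigenspaces for characters $\chi$ of $\Lambda^3H/H$ of finite order. To see which characters occur, we start in genus 3.

Let $F\in T_k(3)$ be fixed by a normal subgroup $\Gamma\subset G_3$ of finite index $d$. We define $\rho(F)$ to be the proportion of $\gamma\in G_3/\Gamma$ for which $F|\gamma$ vanishes on a given boundary divisor of $\X_3$. It depends neither on $\Gamma$ nor on the divisor.

\begin{lm}\label{proportion}
If $F\ne0$, then $\rho(F)\le2k/5$.
\end{lm}

\begin{proof}
The product of the $d$ translates of $F$ is a non-zero section of $\lambda^{dk}$ on $\M_3^\ct$. It vanishes along the irreducible boundary to some order $b\ge d\rho(F)$. For a general elliptic tail, its leading coefficient is a non-zero section of $\lambda^{dk}\otimes\psi^b$ on $\M_{2,1}^\ct$. This section vanishes to order at least $b$ on both boundary branches through $B$, and thus to order at least $2b$ along $B$. By lemma \ref{pair}, $5b\le2dk$.
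\end{proof}

\begin{thm}\label{torelli}
Let $g\ge3$, and let $0\ne F\in T_k(g)$ transform under $\I_g$ by the character $\chi$. If $k<2$, then $\chi=1$. If $k=2$, then $\chi^2=1$.
\end{thm}

\begin{proof}
First let $g=3$. Consider a boundary divisor whose elliptic tail has symplectic basis $a,b$. Moving the node around a loop of class $x$ on the genus 2 component multiplies $F$ by $\chi(a\wedge b\wedge x)^{\pm1}$. On the other hand, we saw in section 2 that $F$ is constant under this motion. So $F$ vanishes on the divisor unless $\chi(a\wedge b\wedge x)=1$ for all $x$ orthogonal to $a$ and $b$, and hence for all $x\in H$.

Suppose that some power of $\chi$ has order $q=p^e>1$, with $p$ prime. This power defines an alternating trilinear form $\phi$ on $H/qH$, with values in $\Z/q$, which is non-zero modulo $p$. Shrink $\Gamma$ so that it acts trivially on $H/qH$. The group $\Sp(3,\Z)$ is transitive on the pairs $a,b\in H/qH$ with $a\cdot b=1$. So $\rho(F)$ is at least the proportion of these pairs for which $\phi(a,b,\cdot)\ne0$.

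The radical of $\phi$ modulo $p$ has dimension at most 3. The proportion of primitive vectors $a$ that reduce into it is thus at most
$$
 \frac{p^3-1}{p^6-1}=\frac1{p^3+1}.
$$
For any other $a$, the alternating form $\phi(a,\cdot,\cdot)$ is non-zero modulo $p$, so its radical has at most $q^4$ elements. This radical then contains at most $q^3$ of the $q^5$ vectors $b$ with $a\cdot b=1$. Together with lemma \ref{proportion} this gives
$$
 \frac{2k}5\ \ge\ \rho(F)\ \ge\ \left(1-\frac1{p^3+1}\right)\left(1-\frac1{q^2}\right).
$$
The right side is always at least $2/3$, so $\chi\ne1$ implies $k\ge5/3$, that is, $k\ge2$. If $\chi^2\ne1$, we can take for $q$ either 4 or an odd prime. The right side is then at least $5/6$, and $k>2$.

Now let $g\ge4$. By theorem \ref{identity}, after replacing $F$ by a translate and $\chi$ by a conjugate, we may assume $F^0\ne0$. Then $F_I\ne0$ for every triple $I$, and $F_I$ transforms by $\chi$ under the elements of $\I_g$ supported on $S_I$. By the genus 3 case, $\chi$ (or $\chi^2$, if $k=2$) is trivial on $\Lambda^3H_1(S_I)$. These subgroups generate $\Lambda^3H$.
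\end{proof}

\begin{cor}\label{descend}
If $k<2$, the value of $F\in T_k(g)$ at a smooth marked curve depends only on its period matrix.
\end{cor}

\begin{proof}
By theorem \ref{torelli}, $F$ is a function on $\X_g/\I_g$. The element $-1\in\Sp(g,\Z)$ induces an involution $\iota$ of this space. It acts on each flag through the involutions of the elliptic tails. So $F-F\circ\iota$ vanishes on all flags, and is zero by theorem \ref{identity}. By the Torelli theorem, two smooth curves with homology markings and the same period matrix differ at most by $\iota$.
\end{proof}

\section{Extension to the Siegel space}

Throughout this section $k<2$. By theorem \ref{torelli}, the action of $G_g$ on $T_k(g)$ factors through $\Mp_g$.

\begin{prop}\label{low}
The map $\tau^*:A_k(g)\to T_k(g)$ is an isomorphism for $g\le4$.
\end{prop}

\begin{proof}
This is clear for $g\le2$. For $g=3$ the period matrices of smooth curves form the complement of a subset of codimension two in $\H_3$. The claim follows from corollary \ref{descend} and Hartogs' theorem.

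Let $g=4$, and let $J\subset\H_4$ be the closure of the set of period matrices of curves. By Igusa \cite{Ig}, $J$ is the reduced divisor of the Schottky form, which has weight 8. So a Siegel form of weight less than 8 that vanishes on $J$ is zero, and $\tau^*$ is injective.

By the local and global Torelli theorems, the nine-dimensional hypersurface $J$ is smooth away from the hyperelliptic and reducible loci, which have dimension 7. Thus $J$ is normal. By corollary \ref{descend}, any $F\in T_k(4)$ defines a holomorphic function on $J$.

We show that any holomorphic function on $J$ which is modular of integral weight $l<8$ extends to a Siegel form. Let $V$ be the quotient of $\H_4$ by a sufficiently small principal congruence subgroup, and let $J_V\subset V$ be the image of $J$. The function is a section of $\lambda^l$ on $J_V$. It is algebraic, because the Satake boundary of $J_V$ has codimension at least two. In view of the exact sequence
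$$
 0\to\lambda^{l-8}\to\lambda^l\to\lambda^l|_{J_V}\to0,
$$
it suffices to show that $H^1(V,\lambda^{l-8})=0$. Let $\overline V$ be a smooth projective toroidal compactification. Lan's higher Koecher principle \cite{La} states that the cohomology of an automorphic bundle on $V$ agrees with that of its canonical extension to $\overline V$ in degrees less than $c-1$, where $c$ is the codimension of the Satake boundary. Here $c=4$. Finally $H^1(\overline V,\lambda^{l-8})=0$ by the Kawamata-Viehweg theorem, as $\lambda$ is nef and big.

This settles $k=1$. For $k=1/2$ or $3/2$, it shows that $\t_mF$ extends to a Siegel form $E_m$, for each even characteristic $m$. The form $\t_nE_m-\t_mE_n$ has weight less than 8 and vanishes on $J$, so it is zero. The theta constants have no common zero on $\H_4$. Hence the quotients $E_m/\t_m$ glue to a holomorphic extension of $F$.
\end{proof}

From now on let $g\ge5$. By the proposition, for $2\le|I|\le4$ we can regard $F_I$ as a modular form on $\H_{|I|}\times\H_1^{g-|I|}$. An element $\gamma$ of the copy of $\Mp_{|I|}$ acting on the indices $I$ is represented by a mapping class supported on $S_I$. Therefore
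\begin{equation}\label{equiv}
 (F|\gamma)_I=F_I|\gamma .
\end{equation}
Permutations of the indices are represented by mapping classes preserving $Y$, so they permute the variables of $F^0$, up to a constant factor.

For $0\le r\le4$ we define an analogue $\Phi_rF\in A_k(r)$ of the Siegel operator, as the limit of $F_{\{1,2,3,4\}}$ when $\tau_{jj}\to i\infty$ for all $j>r$. For $r=0$ it is a constant. The map $\Phi_r$ commutes with $\Mp_r$, and on restrictions of Siegel forms it is the usual iterated Siegel operator.

For $A\in\SL_g(\Z)$ and an integral symmetric matrix $Q$, let $m_A$ and $n_Q$ be the transformations $\tau\mapsto A\tau A'$ and $\tau\mapsto\tau+Q$. We lift them to $\Mp_g$ with automorphy factor 1.

\begin{lm}\label{nocusp}
If $\Phi_4(F|\gamma)=0$ for all $\gamma\in\Mp_g$, then $F=0$.
\end{lm}

\begin{proof}
Suppose $F\ne0$. By theorem \ref{identity}, some $(F|\gamma)^0$ has a non-zero Fourier coefficient, with index $(n_1,\dots,n_g)$. Choose $\gamma$ and the index so that the number of non-zero $n_i$ is as small as possible, and replace $F$ by $F|\gamma$. Since we may permute the indices, the hypothesis shows that this number is at least 5. So we may assume $n_1,\dots,n_4>0$.

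The coefficient of index $(n_5,\dots,n_g)$ in $F_{\{1,2,3,4\}}$ is a non-zero $f\in A_k(4)$. By theorem \ref{singular} it is singular, so $\Phi_3(f|m_A)\ne0$ for some $A\in\SL_4(\Z)$. By theorem \ref{identity} in genus 3, there is $\gamma\in\Mp_3$ such that $\Phi_3(f|m_A\gamma)$ is non-zero on the diagonal. By (\ref{equiv}), $(F|m_A\gamma)^0$ then has a non-zero coefficient with an index of the form $(*,*,*,0,n_5,\dots,n_g)$. This contradicts minimality.
\end{proof}

Let $U_r\subset\Mp_g$ consist of the products $m_An_Q$ in which the first $r$ rows of $A$ are those of the identity matrix, and the upper left $r\times r$ block of $Q$ is zero. This is the semidirect product of $\SL_{g-r}(\Z)$ with the integral unipotent radical of the parabolic subgroup attached to the boundary component $\H_r$. Its elements do not change the upper left $r\times r$ block of $\tau$, and it is normalized by $\Mp_r$.

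\begin{lm}\label{unip}
For $0\le r\le4$ and $u\in U_r$ we have $\Phi_r(F|u)=\Phi_rF$.
\end{lm}

\begin{proof}
We first show, for all $F$, that the two sides agree on diagonal matrices. It is enough to do so for generators of $U_r$. In terms of the elementary matrices $E_{ij}$, we can take $m_{1+E_{ji}}$, $n_{E_{ij}+E_{ji}}$ and $n_{E_{jj}}$, with $j>r$ and $i\ne j$. Each of them acts on two indices $I=\{i,j\}$ only. It does not change the limit of a Siegel form of genus 2 as $\tau_{jj}\to i\infty$. The claim thus follows from (\ref{equiv}).

Now let $\gamma\in\Mp_r$, and apply the claim to $F|\gamma$ and $\gamma^{-1}u\gamma\in U_r$. We find that $(\Phi_r(F|u)-\Phi_rF)|\gamma$ vanishes on the diagonal. Theorem \ref{identity} in genus $r$ finishes the proof.
\end{proof}

\begin{thm}\label{main}
For $k\in\{1/2,\,1,\,3/2\}$ and every $g$, the restriction map $\tau^*:A_k(g)\to T_k(g)$ is an isomorphism.
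\end{thm}

\begin{proof}
By proposition \ref{low} we may assume $g\ge5$. If a Siegel form restricts to zero, then $\Phi_4$ kills all its translates. Its Fourier coefficients of rank at most 4 therefore vanish, and by theorem \ref{singular} it is zero. So $\tau^*$ is injective.

Given $F\in T_k(g)$, we now define the Fourier coefficients $a_F(T)$ of its extension. Let $T$ be a rational positive semidefinite $g\times g$ matrix of rank $r$. If $r\ge4$, put $a_F(T):=0$. If $r\le3$, choose $A\in\SL_g(\Z)$ such that $A'TA=\diag(T_1,0)$, with $T_1$ of size $r$. Let $a_F(T)$ be the coefficient of $T_1$ in $\Phi_r(F|m_A)$.

This does not depend on $A$. Indeed, any other choice has the form $AA_1A_2$, where $A_1=\diag(P,\det P,1,\dots,1)$ for some $P\in\operatorname{GL}_r(\Z)$, and $m_{A_2}\in U_r$. The factor $A_1$ acts on the first four indices only, so it is harmless by (\ref{equiv}). The factor $A_2$ is harmless by lemma \ref{unip}. Put
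$$
 \widehat F(\tau):=\sum_Ta_F(T)\,e^{2\pi i\tr(T\tau)}.
$$

We check convergence. There are only finitely many forms $\Phi_r(F|m_A)$. So the matrices $T$ that occur have bounded denominators, and $|a_F(T)|\le C_\varepsilon e^{\varepsilon\tr T_1}$ for every $\varepsilon>0$. We may choose $T_1$ Minkowski reduced. It is the Gram matrix of a lattice generated by vectors of norms $T_{11},\dots,T_{gg}$, and hence $\tr T_1\le C\tr T$ for an absolute constant $C$. Thus $\widehat F$ is holomorphic on $\H_g$.

If $T$ is supported on the first four indices, then $a_F(T)$ is the corresponding coefficient of $\Phi_4F$. For rank at most 3 this is seen by taking $A\in\SL_4(\Z)$. For rank 4 both coefficients vanish, by theorem \ref{singular}. In other words,
\begin{equation}\label{same}
 \Phi_4\widehat F=\Phi_4F.
\end{equation}

Next we prove that
\begin{equation}\label{modular}
 \widehat{F|\gamma}=\widehat F|\gamma\qquad\hbox{for all }F\in T_k(g),\ \gamma\in\Mp_g.
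\end{equation}
As usual for symmetric Fourier-Jacobi series, cf.~\cite{BR}, we check this on generators. These are the $m_A$, the $n_Q$, and the lifts $w$ of the inversion in the copy of $\SL_2(\Z)$ acting on the first index.

For $m_A$, equation (\ref{modular}) holds by the definition of $a_F$. For $n_Q$ we must show that $a_{F|n_Q}(T)=e^{2\pi i\tr(TQ)}a_F(T)$ when $T$ has rank at most 3. After conjugating by some $m_A$, we may assume that $T$ is supported on the first four indices. Write $Q=Q_1+Q_2$, with $Q_1$ supported on these indices and $n_{Q_2}\in U_4$. The identity then follows from (\ref{equiv}), (\ref{same}) and lemma \ref{unip}.

For $w$, write $\widehat F=\sum_M\widehat F_M$, where $\widehat F_M$ collects the terms for which the lower right $(g-1)\times(g-1)$ block of $T$ is $M$. This is the Fourier expansion with respect to the corresponding block of $\tau$, and $w$ acts on it term by term. We must show that
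$$
 (\widehat{F|w})_M=\widehat F_M|w .
$$
Both sides are zero if $M$ has rank at least 4. The elements $m_{\diag(1,A)}$, $A\in\SL_{g-1}(\Z)$, commute with $w$. So in the remaining case we may assume that $M$ is supported on the indices $2,3,4$. Every positive semidefinite $T$ with lower right block $M$ is then supported on the first four indices. By (\ref{same}), the required identity is the $M$-th term of the identity $\Phi_4(F|w)=(\Phi_4F)|w$. This proves (\ref{modular}).

By (\ref{modular}), $\widehat F$ is fixed by every subgroup that fixes $F$, so $\widehat F\in A_k(g)$. By (\ref{same}) and (\ref{modular}), $\Phi_4$ kills all translates of $F-\tau^*\widehat F$. Lemma \ref{nocusp} gives $F=\tau^*\widehat F$.
\end{proof}

Freitag \cite{Fr2} proved that for $g\ge2r$ every Siegel modular form of weight $r/2$, for any congruence subgroup, is a linear combination of theta series of rank $r$. We thus obtain

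\begin{cor}\label{theta}
Let $r\in\{1,2,3\}$ and $g\ge\max(3,2r)$. The modular forms of weight $r/2$ on the finite \'etale covers of $\M_g^\ct$ are spanned by the series
$$
 \sum_{X\in\Z^{r\times g}}c(X)\exp\left(\pi i\tr(X'LX\tau)\right),
$$
where $L$ is a positive definite rational symmetric $r\times r$ matrix, and $c$ is a function that is periodic modulo some positive integer. In weight $1/2$ this holds for every $g\ge3$.
\end{cor}

\begin{rem}
The isomorphism of theorem \ref{main} commutes with $\Mp_g$, so it preserves the level. It also makes the Hecke operators of the symplectic group act on $T_k(g)$ for $k<2$, although for $g\ge4$ the Hecke correspondences do not preserve the Jacobian locus.
\end{rem}

\section{The Schottky-Jung roots}

Finally we show that the range of weights in theorem \ref{main} cannot be enlarged. Let $N$ consist of the eight characteristics $[0,\delta]$ with $\delta\in\F^3\times\{0\}\subset\F^g$. By \cite{Ts}, the function $R:=R_N$ of (\ref{root}) is holomorphic on Teichm\"uller space. Up to constant factors, the other roots (\ref{root}) are its translates.

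\begin{prop}\label{sharp}
For every $g\ge3$, the form $R$ belongs to $T_2(g)$ and is not the restriction of a Siegel modular form.
\end{prop}

\begin{proof}
The square $R^2$ is a Siegel form of weight 4. So $R$ is fixed, in weight 2, by a subgroup of finite index in $\Mod_g$. A separating twist multiplies $R$ by $(-1)^e$, where $e$ is the order of $R^2$ along the corresponding divisor of $\X_g$.

Along this divisor an even theta constant $\t_m$ has a simple zero if $m$ is odd on both components, and otherwise does not vanish identically, see \cite[Chapter 3]{Fay}. The symplectic group acts on characteristics by affine maps. Hence the parity of $m$ on one of the components is a polynomial of degree at most 2 in $m\in N\simeq\F^3$. Such a polynomial takes the value 1 an even number of times. So $e$ is even, $R$ is invariant under $\K_g$, and $R\in T_2(g)$.

Suppose that $R=\tau^*E$ for a Siegel form $E$. The locus $\H_3\times\H_1^{g-3}$ lies in the image of $\X_g$. Restricting $E$ to it, we obtain a holomorphic square root on $\H_3$ of a product of eight distinct even theta constants. This is impossible: at the period matrix of a smooth hyperelliptic curve of genus 3 exactly one even theta constant vanishes, and its zero is simple.
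\end{proof}

\begin{rem}
The hypothesis on separating twists cannot be dropped either. The same restriction to $\H_3$ shows that, for distinct $m,n\in N$, the weight $1/2$ form $\sqrt{\t_m\t_n}$ is not a Siegel form. These are the functions which the Schottky-Jung proportionality compares with the theta constants of a Prym variety.
\end{rem}

\begin{rem}
Theorem \ref{identity} applies to the roots (\ref{root}). Thus a linear relation among them holds on Teichm\"uller space if and only if it holds on every flag, where it is an identity among theta constants of genus one. Theorem \ref{torelli} shows that in weight 2 no characters of the Torelli group other than quadratic ones can appear. It seems natural to expect that $T_2(g)$ is spanned by Siegel forms together with the roots (\ref{root}), but we have not proved this.
\end{rem}

\begin{thebibliography}{GSM}

\bibitem[Bo]{Bo} M.~Boggi, {\it Fundamental groups of moduli stacks of stable curves of compact type}, Geom. Topol. 13 (2009).

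\bibitem[BR]{BR} J.~H.~Bruinier, M.~Westerholt-Raum, {\it Kudla's modularity conjecture and formal Fourier-Jacobi series}, Forum Math. Pi 3 (2015).

\bibitem[CC]{CC} S.~Carpi, G.~Codogni, {\it Vertex operator algebras, partition functions and Teichm\"uller modular forms}, arXiv:2605.26972.

\bibitem[CFG]{CFG} F.~Cl\'ery, C.~Faber, G.~van der Geer, {\it Concomitants of ternary quartics and vector-valued Siegel and Teichm\"uller modular forms of genus three}, Selecta Math. 26 (2020).

\bibitem[CSB]{CSB} G.~Codogni, N.~I.~Shepherd-Barron, {\it The non-existence of stable Schottky forms}, Compos. Math. 150 (2014).

\bibitem[EH]{EH} D.~Eisenbud, J.~Harris, {\it The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. 90 (1987).

\bibitem[Fa]{Fay} J.~Fay, {\it Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Fr1]{Fr1} E.~Freitag, {\it Ein Verschwindungssatz f\"ur automorphe Formen zur Siegelschen Modulgruppe}, Math. Z. 165 (1979).

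\bibitem[Fr2]{Fr2} E.~Freitag, {\it Singular modular forms and theta relations}, Lecture Notes in Math. 1487, Springer, 1991.

\bibitem[Gr]{Gr} S.~Grushevsky, {\it Superstring scattering amplitudes in higher genus}, Comm. Math. Phys. 287 (2009).

\bibitem[GSM]{GSM} S.~Grushevsky, R.~Salvati Manni, {\it The superstring cosmological constant and the Schottky form in genus 5}, Amer. J. Math. 133 (2011).

\bibitem[Ho]{Ho} R.~Howe, {\it Automorphic forms of low rank}, in Lecture Notes in Math. 880, Springer, 1981.

\bibitem[Ic]{Ic} T.~Ichikawa, {\it On Teichm\"uller modular forms}, Math. Ann. 299 (1994).

\bibitem[Ig]{Ig} J.-I.~Igusa, {\it On the irreducibility of Schottky's divisor}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\bibitem[J1]{J1} D.~Johnson, {\it An abelian quotient of the mapping class group $\I_g$}, Math. Ann. 249 (1980).

\bibitem[J2]{J2} D.~Johnson, {\it The structure of the Torelli group II}, Topology 24 (1985).

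\bibitem[La]{La} K.-W.~Lan, {\it Higher Koecher's principle}, Math. Res. Lett. 23 (2016).

\bibitem[Pu]{Pu} A.~Putman, {\it The Picard group of the moduli space of curves with level structures}, Duke Math. J. 161 (2012).

\bibitem[Re]{Re} H.~L.~Resnikoff, {\it Automorphic forms of singular weight are singular forms}, Math. Ann. 215 (1975).

\bibitem[SM]{SM} R.~Salvati Manni, {\it Remarks on superstring amplitudes in higher genus}, Nuclear Phys. B 801 (2008).

\bibitem[SS]{SS} J.-P.~Serre, H.~M.~Stark, {\it Modular forms of weight $1/2$}, in Lecture Notes in Math. 627, Springer, 1977.

\bibitem[SB]{SB} N.~I.~Shepherd-Barron, {\it Thomae's formulae for non-hyperelliptic curves and spinorial square roots of theta-constants on the moduli space of curves}, arXiv:0802.3014.

\bibitem[Ts]{Ts} S.~Tsuyumine, {\it Thetanullwerte on a moduli space of curves and hyperelliptic loci}, Math. Z. 207 (1991).

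\end{thebibliography}
\end{document}
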